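\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Xx}{{\mathcal X}}
\newcommand{\Yy}{{\mathcal Y}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Jj}{{\mathcal J}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\less}{{\smallsetminus}}
\newcommand{\er}{\hfill$\Diamond$}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[Orbifolds as finite quotients]{Orbifolds as finite quotients and the smooth form of Fulton's question}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57R18, 57M12, 57S17, 57R85}

\begin{document}

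\maketitle
\tableofcontents

\begin{abstract}
An orbifold is locally the quotient of a manifold by a finite group, but often not globally. Fulton asked, for varieties with quotient singularities, whether the underlying space is nevertheless always such a quotient. We show that in the smooth category the answer is yes. For all $n$ and $m$ there is one finite group $G$ such that the underlying space of every smooth $n$-dimensional orbifold with isotropy groups of order at most $m$ is homeomorphic to $M/G$, where the smooth $G$-manifold $M$ covers the orbifold away from a subset of codimension at least two. The same construction shows that every closed orbifold is cobordant to a global quotient by a finite group. It starts from the model of McDuff and Wehrheim, in which the product of the local groups acts on a branched manifold, and removes the codimension one branching of that model.
\end{abstract}

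\section{Introduction}

Orbifolds, introduced by Satake in the 1950s, are spaces modelled on quotients of manifolds by finite groups. The easiest ones to work with are the global quotients $[M/G]$ with $G$ finite, but already a sphere with one cone point is not of this form. Two substitutes are available for an arbitrary compact orbifold.

\begin{itemize}
\item[(a)] It is the quotient of a manifold by an almost free action of a compact Lie group.\footnote{For effective orbifolds one uses the frame bundle. The general case is due to Pardon \cite{P1}, whose theorem also covers noncompact orbifolds of bounded dimension and isotropy order.}
\item[(b)] Its underlying space is the quotient of a non-Hausdorff, or branched, manifold by a finite group.\footnote{Resolutions by branched manifolds are due to McDuff \cite{M1,M2}. The form used here, which applies also to polyfolds, is that of McDuff and Wehrheim \cite{MW}.}
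\end{itemize}

In (a) the group has positive dimension. In (b) the group is finite, but the space on which it acts has sheets that come apart along hypersurfaces. One is led to ask whether the underlying space of an orbifold is always the quotient of a genuine manifold by a finite group.

For varieties with quotient singularities this question is due to Fulton, and is recorded in \cite[Question~1.1]{GS}. Geraschenko and Satriano answer it there for quasi-projective quotients of smooth varieties by tori. They also formulate a stronger version for stacks, which asks for a map $[M/G]\to\Xx$ that only forgets part of the isotropy. In characteristic zero one may have a linear algebraic group in place of a finite one \cite{EHKV}, or, in the quasi-projective case, a smooth finite cover without a group action \cite{KV}.

This paper settles the question, in its stronger version, for smooth orbifolds. In dimensions at most three the weak version is easy, because the underlying space of an oriented orbifold is then a manifold. This fails from dimension four on (see \cite{La}), and we know of no earlier answer in any such dimension. Our hypothesis is the same as Pardon's, namely a bound on the orders of the isotropy groups, and it cannot be dropped. As in his theorem, the group depends only on this bound and on the dimension. The proof uses cutoff functions, so it does not decide the question for algebraic varieties.

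A variant of the construction applies to the orbifold bordism groups studied by Druschel \cite{Dr} and Pardon \cite{P2}. It shows that every bordism class, with no need to pass to a multiple, contains a global quotient by a finite group.

\subsection{Overview of constructions}

Suppose that an orbifold is covered by open sets $O_1,\dots,O_N$, each a quotient $[U_i/G_i]$. McDuff and Wehrheim \cite[\S4.1, \S5.2]{MW} describe the intersection $O_I=\bigcap_{i\in I}O_i$ by the fibre product $U_I$ of the $U_i$, and then reduce the cover so that only nested index sets interact. The single finite group $\prod_i G_i$ then accounts for all the isotropy, and transversality is achieved by a generic member of one finite dimensional family of perturbations. Our argument takes over these three features.

In their model the sheets over neighbouring regions are identified by many-to-one projections, and this causes the branching. We match the sheets bijectively instead. That is possible across each wall between two regions, but the choices need not be consistent where walls meet. The steps are as follows.

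\begin{itemize}
\item[(i)] We enlarge each $U_I$ to a torsor $T_I$ under the full product group. For a suitable atlas, Lemma~\ref{lem:standard} provides a bounded, nonempty supply of isomorphisms between these torsors.

\item[(ii)] Proposition~\ref{prop:q} constructs a manifold $Z$, a finite group $K$ acting on it, and a homeomorphism $Z/K\cong\R^N$. The manifold $Z$ has one wall for each nonempty $J\subset\{1,\dots,N\}$, and two walls meet only if their index sets are nested. Thus we apply the reduction to the walls between the regions.

\item[(iii)] Proposition~\ref{prop:glue} glues copies of the $T_I$ to a finite covering, by a manifold, of an open subset $\Nn$ of $\Xx\times Z$. Consistency is obtained by making the choice of matchings part of the label of a sheet, and changing it by conjugation whenever a wall is crossed. This device is due to Gaifullin \cite[\S4]{Ga}, who used it to realize homology classes by manifolds glued from permutahedra.

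\item[(iv)] In \S\ref{sec:proofs} we cut $\Nn$ down to dimension $n$ by an equation with a generic constant term. Modulo $K$, the solution set is a graph over $|\Xx|$.
\end{itemize}

\medskip\noindent{\bf Note to the reader:} The results are stated in \S\ref{ss:main}. Their proofs in \S\ref{sec:proofs} can be read directly after the statements in \S\ref{ss:structure}. The gluing argument, which is the centre of the paper, is in \S\ref{ss:glue} and relies on \S\ref{sec:atlas}.

\section{Terminology and main results}

\subsection{Statement of main theorems}\label{ss:main}

By an orbifold we mean a proper \'etale Lie groupoid $\Xx$, up to equivalence, whose object and morphism manifolds are Hausdorff and second countable. It need not be compact, connected, effective or orientable. Except in the case of cobordisms it has no boundary, although mirrors are allowed. We write $|\Xx|$ for the underlying space and $H_x$ for the isotropy group of an object $x$.

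\begin{defn}
{\rm (i)} An orbifold has {\bf type $(n,m)$} if it has dimension $n$ and all its isotropy groups have order at most $m$.

{\rm (ii)} A {\bf linear chart} is an open suborbifold of the form $[B/H]$, where $B$ is an open ball centred at the origin of an orthogonal representation of a finite group $H$.
\end{defn}

Linear charts form a basis for the topology of $|\Xx|$, and a compact $n$-dimensional orbifold has type $(n,m)$ for some $m$.

\begin{theorem}[{\bf Global finite quotients}]\label{thm:main}
For all $n\ge0$ and $m\ge1$ there is a finite group $G=G(n,m)$ such that each orbifold $\Xx$ of type $(n,m)$ admits a smooth map
$$
p:[M/G]\to\Xx,
$$
where $M$ is a smooth $n$-manifold with a smooth $G$-action, with the following properties.
\begin{itemize}
\item[(i)] The map $p$ induces a homeomorphism $M/G\to|\Xx|$. In particular $M$ is compact if $\Xx$ is.
\item[(ii)] For each $\xi\in M$ the homomorphism $G_\xi\to H_{p(\xi)}$ is surjective. Its kernel acts faithfully on $T_\xi M$, and in a suitable basis does so by diagonal matrices with entries $\pm1$ and determinant $1$.
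\item[(iii)] The points at which this kernel is nontrivial form a finite union of closed submanifolds of codimension at least two. At all other points $p$ is a local isomorphism of orbifolds.
\item[(iv)] The bundle $TM$ is stably isomorphic to the pullback of $T\Xx$. If $\Xx$ is oriented, then $M$ has a $G$-invariant orientation.
\end{itemize}
\end{theorem}

Parts (i) and (ii) together are the smooth counterpart of the question for stacks in \cite[\S1]{GS}. If $|\Xx|$ is connected, one can make $M$ connected by passing to a component and its stabilizer.

\begin{theorem}[{\bf Bordism to a global quotient}]\label{thm:bord}
Let $\Xx$ have type $(n,m)$ and let $G=G(n,m)$. There are a smooth $G$-manifold $M'$, an orbifold $\Cc$ with boundary $\Xx\sqcup[M'/G]$, and a proper smooth map $r:\Cc\to\Xx$ such that:
\begin{itemize}
\item[(i)] $r$ is the identity on $\Xx$, and is an isomorphism on every isotropy group;
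\item[(ii)] for some $k$ there is an isomorphism $T\Cc\oplus\R^k\cong r^*T\Xx\oplus\R^{k+1}$ that is the identity over a collar of $\Xx$.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor:main}
\begin{itemize}
\item[(i)] Every class in the unoriented, oriented or stably complex bordism of closed orbifolds is represented by a global quotient by a finite group.
\item[(ii)] Let $s$ be a section with compact zero set of a vector bundle $E$ over an orbifold $\Xx$ of type $(n,m)$. Then $(\Xx,E,s)$ is cobordant, through a triple with compact zero set, to a triple whose base is a global quotient by $G(n,m)$.
\item[(iii)] Let $X$ be a smooth $n$-manifold and $\alpha\in H^2(X;\Z/m)$. There is a regular branched covering $M\to M/G(n,m)\cong X$, with $M$ smooth, on which $\alpha$ pulls back to zero.
\end{itemize}
\end{cor}

\begin{rmk}\rm
A bound on the isotropy orders is clearly necessary for Theorem~\ref{thm:main}(ii). It cannot be dropped even in (i). Take a noncompact $4$-orbifold that has, for every $k$, a point with link $S^3/\Z_k$, where $\Z_k$ acts freely. Every point of a $4$-dimensional quotient $M/G$ has a link $S^3/G_\xi$, whose fundamental group is a quotient of $G_\xi$ by \cite{Ar}. Since the homotopy type of the link is a topological invariant, we would have $k\le|G|$ for all $k$. \er
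\end{rmk}

\subsection{Coverings of orbifolds}

Let $O\subset|\Xx|$ be open. We write $x\in O$ if the object $x$ lies over $O$. A {\bf covering} $T$ over $O$ is a finite covering space of the manifold of these objects, together with a continuous action of the morphisms. Thus $H_x$ acts on the finite fibre $T(x)$. Isomorphisms of coverings are required to commute with the morphisms. Coverings can be pulled back, multiplied fibrewise, and glued along an open cover by isomorphisms that satisfy the cocycle condition. Over a linear chart $[B/H]$, taking the fibre at the centre identifies coverings with finite $H$-sets.

A covering is a {\bf $\Gamma$-torsor} if it has an action of the group $\Gamma$ that is simply transitive on each fibre. It is {\bf free} if each $H_x$ acts freely on $T(x)$. The total space of a covering is an orbifold, and is a manifold exactly when the covering is free.

\begin{lemma}\label{lem:galois}
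Let a finite group $K$ act on an orbifold $\Yy$ that has a free covering of degree $d$, and put $D=d|K|$. Then $[\Yy/K]\cong[M/S_D]$ for a manifold $M$ with a smooth action of the symmetric group $S_D$. Moreover $M\to[\Yy/K]$ factors through a finite covering $M\to\Yy$.
\end{lemma}

\begin{proof}
The total space $W$ of the given covering is a manifold, and the composite $W\to\Yy\to[\Yy/K]$ is a covering of degree $D$. Let $M$ be the covering of $[\Yy/K]$ whose fibres consist of the bijections from $\{1,\dots,D\}$ to the fibres of $W$. It is an $S_D$-torsor, so $[\Yy/K]\cong[M/S_D]$. Evaluation at $1$ makes $M$ a finite covering of $W$, and hence a manifold.
\end{proof}

\section{Atlases and their torsors}\label{sec:atlas}

From now on $\Xx$ has type $(n,m)$, and we put
$$
N=n+1,\qquad A=\{1,\dots,N\},\qquad \Gamma=S_m .
$$
Every isotropy group of $\Xx$ embeds in $\Gamma$. This section builds the fibre products of \cite[\S5.2]{MW} from an atlas in which both the number of charts and the groups are independent of $\Xx$.

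\subsection{Atlases with trivial overlaps}

We use Ostrand's theorem \cite{Os}: every open cover of a paracompact Hausdorff space of covering dimension at most $n$ has an open refinement that is a union of $n+1$ families, each consisting of pairwise disjoint sets. It applies to $|\Xx|$, which is separable, metrizable, and a countable union of compact $n$-dimensional polyhedra.

\begin{lemma}\label{lem:atlas}
There exist
\begin{itemize}
\item[(a)] an open cover $(O_i)_{i\in A}$ of $|\Xx|$ and a free $\Gamma$-torsor $U_i$ over each $O_i$;
\item[(b)] for $i\ne j$, maps $\gamma_{ij}:U_i(x)\times U_j(x)\to\Gamma$, defined for $x\in O_i\cap O_j$, that are locally constant in $x$, invariant under morphisms, and satisfy
$$
\gamma_{ij}(u,gu')=g\,\gamma_{ij}(u,u')\qquad(g\in\Gamma);
$$
\item[(c)] a smooth map $h=(h_i)_{i\in A}:\Xx\to[-1,1]^N$ such that $h_i=-1$ outside $O_i$ and $\max_ih_i=1$ everywhere.
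\end{itemize}
\end{lemma}

\begin{proof}
Cover $|\Xx|$ by linear charts $\Omega_a=[B_a/H_a]$. An embedding $H_a\subset\Gamma$ makes $\Gamma$ a free $H_a$-set by right multiplication, and so defines a free $\Gamma$-torsor $Q_a$ over $\Omega_a$. By paracompactness this cover has a star refinement, and we may take it to consist of linear charts $V_b$. So for each $b$ there is $a(b)$ such that $\Omega_{a(b)}$ contains every $V_{b'}$ that meets $V_b$.

Refine $(V_b)$ to $N$ families of disjoint open sets, and let $O_i$ be the union of the $i$th family. For each member $C$ of that family choose $b(C)$ with $C\subset V_{b(C)}$, and define $U_i$ over $C$ to be the restriction of $Q_{a(b(C))}$. This gives (a).

The set $O_i\cap O_j$ is a disjoint union of open sets $C\cap C'$, so it suffices to define $\gamma_{ij}$ over one nonempty such set. Put $b=b(C)$ and $b'=b(C')$. Both $Q_{a(b)}$ and $Q_{a(b')}$ are defined over all of $V_b=[B/H]$, where they correspond to $H$-sets $S$ and $S'$ with commuting simply transitive actions of $\Gamma$. For one element $u$ of each $H$-orbit in $S$, choose a $\Gamma$-equivariant bijection $\gamma(u,\cdot):S'\to\Gamma$. Because $H$ acts freely on $S$, these choices extend uniquely to an $H$-invariant map $\gamma:S\times S'\to\Gamma$, which is equivariant in the second variable. Restriction to $C\cap C'$ gives (b).

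For (c), take a smooth partition of unity $(\varphi_i)$ subordinate to $(O_i)$. Put $h_i=\psi\circ\varphi_i$, where $\psi:[0,1]\to[-1,1]$ is smooth, $\psi(0)=-1$, and $\psi=1$ on $[1/N,1]$.
\end{proof}

We fix such data for the rest of the paper.

\subsection{Standard isomorphisms}

For $\emptyset\ne I\subset A$ define coverings $U_I$ and $T_I$ over $O_I=\bigcap_{i\in I}O_i$ by
$$
U_I(x)=\prod_{i\in I}U_i(x),\qquad T_I(x)=U_I(x)\times\Gamma^{A\less I}.
$$
Each $T_I$ is a free $\Gamma^A$-torsor. We will compare them by isomorphisms of coverings that need not be $\Gamma^A$-equivariant. There can be infinitely many of these, so we single out a finite collection.

Let $I\subset L\subset A$. An element $u\in U_L(x)$ determines a bijection
$$
e_{I,u}:\Gamma^A\to T_I(x),\qquad g\mapsto\bigl((g_iu_i)_{i\in I},(g_i)_{i\notin I}\bigr).
$$
The {\bf pattern} of $u$ is the array
$$
\tau_L(u)=\bigl(\gamma_{ij}(gu_i,g'u_j)\bigr)_{i\ne j\in L,\ g,g'\in\Gamma}.
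$$
It takes at most $|\Gamma|^{N^2|\Gamma|^2}$ values.

\begin{defn}
Let $I,I'$ be nonempty subsets of $L$. An isomorphism of coverings $\phi:T_I\to T_{I'}$ over $O_L$ is {\bf $L$-standard} if, as $x\in O_L$ and $u\in U_L(x)$ vary, the permutation $e_{I',u}^{-1}\circ\phi\circ e_{I,u}$ of $\Gamma^A$ depends only on $\tau_L(u)$.
\end{defn}

\begin{lemma}\label{lem:standard}
\begin{itemize}
\item[(i)] The number of $L$-standard isomorphisms $T_I\to T_{I'}$ is bounded in terms of $n$ and $m$.
\item[(ii)] Composites and inverses of $L$-standard isomorphisms are $L$-standard. If $L\subset L'$, their restrictions to $O_{L'}$ are $L'$-standard.
\item[(iii)] If $I\cap I'\ne\emptyset$, there is an $L$-standard isomorphism $T_I\to T_{I'}$.
\end{itemize}
\end{lemma}

\begin{proof}
An $L$-standard isomorphism is determined by a function from the set of patterns that occur to the permutations of $\Gamma^A$. This proves (i). The first claim in (ii) is immediate. The second holds because the pattern of $u\in U_{L'}(x)$ determines that of its projection to $U_L(x)$.

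For (iii), choose $i\in I\cap I'$. By (ii) it suffices to treat the case $I'=\{i\}$. Define $\phi$ by replacing the coordinate $u_j$ with $\gamma_{ij}(u_i,u_j)\in\Gamma$ for each $j\in I\less\{i\}$, and keeping the other coordinates. This is an isomorphism by Lemma~\ref{lem:atlas}(b). The associated permutation of $\Gamma^A$ replaces $g_j$ with $\gamma_{ij}(g_iu_i,g_ju_j)$ for the same $j$, so it depends only on the pattern of $u$.
\end{proof}

\section{General construction principles}

We first state the results on the auxiliary manifold $Z$ and on coverings of open subsets of $\Xx\times Z$. The proofs are in \S\ref{ss:Z} and \S\ref{ss:glue}.

\subsection{The structure of $Z$ and $\Nn_f$}\label{ss:structure}

Let $\Jj$ be the set of nonempty subsets of $A$. A {\bf chain} is a subset of $\Jj$ that is totally ordered by inclusion. For $v\in\R^N$ and $J\subset A$ put
$$
\ell_J(v)=\sum_{j\in J}v_j-|J|^2,
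$$
so that $\ell_\emptyset=0$, and define
$$
Z=\bigl\{z=(v,y)\in\R^N\times\R^\Jj\ \big|\ y_J^2=\ell_J(v)\text{ for all }J\in\Jj\bigr\}.
$$
We abbreviate $y_{\{j\}}$ to $y_j$. The group $\Sigma=\{\pm1\}^\Jj$ acts on $Z$ by changing the signs of the $y_J$, with quotient the polyhedron $P=\{v\mid\ell_J(v)\ge0\text{ for all }J\}$. Let $r_J\in\Sigma$ be the element that changes only the $J$th sign.\footnote{$Z$ is the manifold that Davis and Januszkiewicz \cite{DJ} associate to the simple polyhedron $P$. Quotients of such manifolds by subgroups that do not act freely are studied in \cite{Er}.}

\begin{lemma}\label{lem:Z}
\begin{itemize}
\item[(i)] For each $z\in Z$ the set $\sigma(z)=\{J\in\Jj\mid|y_J|<1\}$ is a chain.
\item[(ii)] If $j\in J\in\sigma(z)$, then $|y_j|<N$.
\item[(iii)] The equations of $Z$ cut it out transversally, so that $Z$ is an $N$-manifold with stably trivial tangent bundle. Near any point, the $y_J$ that vanish at that point, together with suitable linear functions of $v$, are coordinates on $Z$.
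\end{itemize}
\end{lemma}

Fix a smooth, odd, nondecreasing function $\beta:\R\to[-1,1]$ with $\beta'(0)>0$ and $\beta(t)=1$ for $t\ge1$. Define $q:Z\to\R^N$ and a subgroup $K\subset\Sigma$ by
\begin{equation}\label{eq:q}
q_j(z)=\frac{y_j}{2N}\prod_{\substack{\max J=j\\|J|\ge2}}\beta(y_J),\qquad
K=\Bigl\{\delta\in\Sigma\ \Big|\prod_{\max J=j}\delta_J=1\text{ for all }j\Bigr\}.
\end{equation}

\begin{prop}\label{prop:q}
\begin{itemize}
\item[(i)] The map $q$ is smooth and $K$-invariant, and induces a homeomorphism $Z/K\to\R^N$.
\item[(ii)] It is a local diffeomorphism at each point whose stabilizer in $K$ is trivial.
\end{itemize}
\end{prop}

The gluing construction works for a class of maps that includes $q$.

\begin{defn}\label{def:adm}
A {\bf labelling} assigns to each $\eta\in\Sigma$ a subset $I(\eta)\subset A$ in such a way that
\begin{equation}\label{eq:label}
I(r_J\eta)\less J=I(\eta)\less J\qquad\text{for all }\eta\in\Sigma,\ J\in\Jj .
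\end{equation}
A continuous map $f:Z\to\R^N$ is {\bf admissible} if there is a labelling for which the following hold.
\begin{itemize}
\item[(A1)] If $\eta_Jy_J\ge0$ for all $J$, then $f_j(z)\ge0$ for $j\in I(\eta)$ and $f_j(z)\le0$ for $j\notin I(\eta)$.
\item[(A2)] If $j\in J\in\sigma(z)$, then $|f_j(z)|\le\frac12$.
\end{itemize}
\end{defn}

Below, $\|\cdot\|$ is the maximum norm on $\R^N$.

\begin{prop}\label{prop:glue}
There is an integer $d=d(n,m)\ge1$ such that, for every admissible $f$, the open suborbifold
$$
\Nn_f=\bigl\{(x,z)\in\Xx\times Z\ \big|\ \|h(x)-f(z)\|<\tfrac12\bigr\}
$$
has a free covering of degree $d$.
\end{prop}

\subsection{The manifold $Z$ and its relation to $\R^N$}\label{ss:Z}

\begin{proof}[Proof of Lemma~\ref{lem:Z}]
Expanding the squares gives
$$
\ell_J+\ell_{J'}=\ell_{J\cup J'}+\ell_{J\cap J'}+2\,|J\less J'|\,|J'\less J| .
$$
Hence $y_J^2+y_{J'}^2\ge2$ on $Z$ unless $J$ and $J'$ are nested. This proves (i).

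On $Z$ we have $v_i=1+y_i^2>0$ for all $i$. If $j\in J\in\sigma(z)$, then
$$
1+y_j^2=v_j\le\ell_J(v)+|J|^2<1+N^2,
$$
which proves (ii).

Near a given point, each equation with $y_J\ne0$ can be solved for $y_J$. The remaining $J$ form a chain, so the corresponding $\ell_J$ have independent differentials. Complete these $\ell_J$ to affine coordinates on $\R^N$ by linear functions of $v$. The remaining equations then express these $\ell_J$ in terms of the $y_J$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:q}]
\step{Proof of (i):} Since $\beta$ is odd, $q_j(\delta z)=\bigl(\prod_{\max J=j}\delta_J\bigr)q_j(z)$ for $\delta\in\Sigma$. So $q$ is $K$-invariant, and $|q_j(z)|=\bar q_j(v)$ for a map $\bar q:P\to[0,\infty)^N$.

The function $\bar q_j$ depends only on $v_1,\dots,v_j$. With $v_1,\dots,v_{j-1}$ fixed, the inequalities $\ell_J\ge0$ with $\max J=j$ confine $v_j$ to a closed half-line. On this half-line $\bar q_j$ is continuous and vanishes at the endpoint. Beyond the endpoint it is the product of $\sqrt{v_j-1}$ with positive nondecreasing functions, so it increases strictly to infinity. Solving successively for $v_1,\dots,v_N$, we find that $\bar q$ is bijective. Since the sign of $q_j$ is reversed by $r_{\{j\}}$, the map $q$ is surjective.

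Suppose that $q(z)=q(z')$. Then $v=v'$, so $z'=\delta z$ for some $\delta\in\Sigma$. If $q_j(z)\ne0$, then $\prod_{\max J=j}\delta_J=1$. If $q_j(z)=0$, then $y_J=0$ for some $J$ with $\max J=j$, and we can make this product equal to $1$ by changing $\delta_J$, without changing $\delta z$. So we may take $\delta\in K$, and the fibres of $q$ are the $K$-orbits.

If $|y_j|\ge N$, then $|q_j(z)|=|y_j|/2N$ by Lemma~\ref{lem:Z}(ii). A bound on $q(z)$ therefore bounds $v$, and hence $z$. Thus $q$ is proper, and the continuous bijection $Z/K\to\R^N$ is a homeomorphism.

\step{Proof of (ii):} The stabilizer of $z$ in $K$ is trivial exactly when the sets $J$ with $y_J=0$ at $z$ have distinct maxima. Put $w_j=y_J$ if $j$ is the maximum of such a set $J$, and $w_j=v_j$ otherwise. By induction on $j$, the equations of $Z$ express $v_j$, and all $y_J$ with $\max J=j$, as smooth functions of $w_1,\dots,w_j$ near $z$. So the $w_j$ are coordinates in which the Jacobian of $q$ is triangular.

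If $w_j=y_J$, then $q_j$ is the product of $w_j$ or $\beta(w_j)$ with a function that is nonzero at $z$. If $w_j=v_j$, then $|q_j|$ is the product of $\sqrt{v_j-1}>0$ with positive functions that are nondecreasing in $v_j$. In both cases $\partial q_j/\partial w_j\ne0$ at $z$.
\end{proof}

\subsection{Matchings and the covering of $\Nn_f$}\label{ss:glue}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Fix a labelling as in Definition~\ref{def:adm}.

\step{Step 1:} {\it Matchings.}

For $J\in\Jj$ put
$$
T^J=\bigsqcup_{\eta\,:\,I(\eta)\not\subset J}\{\eta\}\times T_{I(\eta)}\big|_{O_{I(\eta)\cup J}}\,.
$$
If $J\subset J'$, then $T^{J'}\subset T^J$. By \eqref{eq:label}, replacing $\eta$ with $r_J\eta$ changes neither the set $I(\eta)\cup J'$ nor the condition $I(\eta)\not\subset J'$; here $J'=J$ is allowed.

A {\bf $J$-matching} is an involution of $T^J$ that carries the summand indexed by each $\eta$ to the summand indexed by $r_J\eta$, by an $(I(\eta)\cup J)$-standard isomorphism. Let $\Lambda_J$ be the set of $J$-matchings.

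The indices of the summands fall into pairs $\{\eta,r_J\eta\}$, and $I(\eta)\cap I(r_J\eta)$ contains the nonempty set $I(\eta)\less J$. By Lemma~\ref{lem:standard}(iii) we can choose a standard isomorphism for each pair, and use its inverse in the other direction. So $\Lambda_J$ is nonempty. (If $T^J$ is empty, then $\Lambda_J$ has one element.) By Lemma~\ref{lem:standard}(i), the size of the nonempty set
$$
\Lambda=\prod_{J\in\Jj}\Lambda_J
$$
is bounded in terms of $n$ and $m$.

Let $J\subsetneq J'$, $a\in\Lambda_J$ and $b\in\Lambda_{J'}$. By the first paragraph, $a$ preserves $T^{J'}$. So $aba$ is an involution of $T^{J'}$, and it carries the summand $\eta$ to the summand $r_Jr_{J'}r_J\eta=r_{J'}\eta$. It is the composite of three isomorphisms, each of which is $(I(\eta)\cup J')$-standard after restriction, by Lemma~\ref{lem:standard}(ii). Hence $aba\in\Lambda_{J'}$.

\step{Step 2:} {\it Commuting involutions.}

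Following \cite[\S4]{Ga}, define $s_J:T^J\times\Lambda\to T^J\times\Lambda$ by
$$
s_J(t,\lambda)=(\lambda_J(t),\lambda'),\qquad
\lambda'_{J''}=\begin{cases}\lambda_J\lambda_{J''}\lambda_J&\text{if }J''\supsetneq J,\\ \lambda_{J''}&\text{otherwise.}\end{cases}
$$
Since $\lambda'_J=\lambda_J$, this is an involution. For $J\subsetneq J'$ both $s_J$ and $s_{J'}$ preserve $T^{J'}\times\Lambda$, and we claim that they commute there. Write $a=\lambda_J$ and $b=\lambda_{J'}$. Note that $s_{J'}$ does not alter $a$ or $b$, while $s_J$ keeps $a$ and replaces $b$ with $aba$.
\begin{itemize}
\item The point $t$ goes to $ab(t)$ if $s_{J'}$ is applied first, and to $(aba)a(t)=ab(t)$ if $s_J$ is applied first.
\item If $J''\supsetneq J'$, then $c=\lambda_{J''}$ goes to $abcba$ in the first order, and to $(aba)(aca)(aba)=abcba$ in the second.
\item If $J''$ strictly contains $J$ but does not strictly contain $J'$, then $c=\lambda_{J''}$ goes to $aca$ in either order.
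\item All other components of $\lambda$ are unchanged.
\end{itemize}
This proves the claim. Consequently, for a chain with largest member $L$, the $s_J$ with $J$ in the chain are commuting involutions of $T^L\times\Lambda$.

\step{Step 3:} {\it An open cover of $\Nn_f$.}

For $\eta\in\Sigma$ let
$$
\Nn_\eta=\{(x,z)\in\Nn_f\mid\eta_Jy_J>-1\text{ for all }J\in\Jj\}.
$$
These open sets cover $\Nn_f$. Let $(x,z)\in\Nn_\eta$, and let $L$ be the largest member of the chain $\sigma(z)$, or $L=\emptyset$ if the chain is empty. We claim that
\begin{equation}\label{eq:domain}
I(\eta)\not\subset L\qquad\text{and}\qquad x\in O_{I(\eta)\cup L}.
\end{equation}

Obtain $\eta'$ from $\eta$ by reversing the signs for which $\eta_Jy_J<0$. These $J$ lie in $\sigma(z)$, so $I(\eta')\less L=I(\eta)\less L$ by \eqref{eq:label}. Condition (A1) applies to $\eta'$ and $z$.

If $j\in L$, then $f_j(z)\ge-\frac12$ by (A2). If $j\in I(\eta)\less L$, then $f_j(z)\ge0$ by (A1). In both cases $h_j(x)>-1$, so that $x\in O_j$. Next choose $i$ with $h_i(x)=1$. Then $f_i(z)>\frac12$, so $i\notin L$ by (A2) and $i\in I(\eta')$ by (A1). Hence $i\in I(\eta)\less L$, which proves \eqref{eq:domain}.

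\step{Step 4:} {\it Gluing.}

By \eqref{eq:domain}, whenever $\Nn_\eta$ is nonempty the set $I(\eta)$ is nonempty and $\Nn_\eta$ projects into $O_{I(\eta)}$. So there is a covering $W_\eta$ of $\Nn_\eta$ with fibres
$$
W_\eta(x,z)=\{\eta\}\times T_{I(\eta)}(x)\times\Lambda .
$$
It has degree $|\Gamma|^N|\Lambda|$. It is free, because the isotropy group at $(x,z)$ is $H_x$ and $T_{I(\eta)}$ is free. Again by \eqref{eq:domain}, the fibre $W_\eta(x,z)$ lies in $T^J\times\Lambda$ for every $J\in\sigma(z)$.

Let $\Delta(\eta,\eta')$ be the set of $J$ with $\eta_J\ne\eta'_J$. At each point $(x,z)\in\Nn_\eta\cap\Nn_{\eta'}$ we have $\Delta(\eta,\eta')\subset\sigma(z)$. Therefore, by Step 2,
$$
\phi_{\eta'\eta}=\prod_{J\in\Delta(\eta,\eta')}s_J
$$
is a well defined isomorphism $W_\eta\to W_{\eta'}$ over $\Nn_\eta\cap\Nn_{\eta'}$.

At a point $(x,z)$ of $\Nn_\eta\cap\Nn_{\eta'}\cap\Nn_{\eta''}$, all three sets $\Delta$ lie in the one chain $\sigma(z)$. Further, $\Delta(\eta,\eta'')$ is the symmetric difference of $\Delta(\eta,\eta')$ and $\Delta(\eta',\eta'')$. Since the $s_J$ with $J\in\sigma(z)$ are commuting involutions, it follows that $\phi_{\eta''\eta'}\phi_{\eta'\eta}=\phi_{\eta''\eta}$.

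Thus the $W_\eta$ glue to a free covering of $\Nn_f$ of degree $|\Gamma|^N|\Lambda|$. By Step 1 this degree is at most a number $d_0(n,m)$. A disjoint union of copies of the covering has degree $d=d_0!$.
\end{proof}

\section{Proofs of Main Theorems}\label{sec:proofs}

We take $G(n,m)=S_D$, where $D=d(n,m)\,|K|$.

\subsection{The construction of $M$ from $\Xx$}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define
$$
I(\eta)=\Bigl\{j\in A\ \Big|\prod_{\max J=j}\eta_J=1\Bigr\}.
$$
This is a labelling, because $r_J$ affects only the element $\max J$ of $J$. The map $q$ satisfies (A1) by \eqref{eq:q}. It satisfies (A2) by Lemma~\ref{lem:Z}(ii), since $|q_j|\le|y_j|/2N$. So $q$ is admissible.

Consider the $K$-invariant smooth map
$$
F:\Xx\times Z\to\R^N,\qquad F(x,z)=h(x)-q(z).
$$
By Sard's theorem, applied in countably many charts, it has a regular value $c$ with $\|c\|<\frac12$. Then $\Yy=F^{-1}(c)$ is a $K$-invariant $n$-dimensional suborbifold of $\Nn_q$. By Proposition~\ref{prop:glue} it has a free covering of degree $d$, so Lemma~\ref{lem:galois} gives a $G$-manifold $M$ with
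$$
[M/G]\cong[\Yy/K].
$$
Let $p$ be the map induced by the projection $\Yy\to\Xx$.

\step{Proof of (i):} We have
$$
M/G=|\Yy|/K=\bigl\{(x,[z])\in|\Xx|\times(Z/K)\ \big|\ q(z)=h(x)-c\bigr\}.
$$
By Proposition~\ref{prop:q}(i) this is the graph of a continuous map $|\Xx|\to Z/K$. Hence it projects homeomorphically onto $|\Xx|$.

\step{Proof of (ii):} The isotropy group of $[\Yy/K]$ at $(x,z)$ is $H_x\times K_z$, and $p$ induces the projection to $H_x$. An element $\delta\in K_z$ changes the signs of an even number of the $y_J$, all of which vanish at $z$. By Lemma~\ref{lem:Z}(iii) these $y_J$ are among the local coordinates on $Z$, and the other coordinates are fixed by $\delta$. So $K_z$ acts faithfully and diagonally on $T_x\Xx\oplus T_zZ$, with determinant $1$. Since $F$ is $K$-invariant, $dF$ vanishes on the $(-1)$-eigenspace of every $\delta\in K_z$. These eigenspaces are therefore tangent to $\Yy$, and (ii) follows.

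\step{Proof of (iii):} By the previous paragraph, the fixed set in $\Yy$ of each $\delta\in K\less\{1\}$ is a closed suborbifold of codimension at least two. The points of $M$ with nontrivial kernel are the preimages of these finitely many sets under the covering $M\to\Yy$. If $K_z$ is trivial, then $q$ is a local diffeomorphism at $z$ by Proposition~\ref{prop:q}(ii). Near $(x,z)$ the orbifold $\Yy$ is then the graph of the smooth map $q^{-1}\circ(h-c)$, so $p$ is a local isomorphism there.

\step{Proof of (iv):} Since $c$ is a regular value, $T\Yy\oplus\R^N$ is isomorphic to the restriction of $T\Xx\oplus TZ$. The first claim follows because $TZ$ is stably trivial and $M$ covers $\Yy$. The defining equations orient $Z$. Each $\delta\in K$ preserves these equations and has determinant $1$ on the ambient space, so it preserves the orientation. As $F$ is $K$-invariant, an orientation of $\Xx$ induces a $K$-invariant orientation of $\Yy$, and hence an orientation of $[M/G]$.
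\end{proof}

\subsection{The construction of the cobordism}

We now replace $q$ with an admissible map of degree one. Its role is similar to that of the degree one maps in Gromov's hyperbolization constructions \cite[\S3.4]{Gr}.

\begin{proof}[Proof of Theorem~\ref{thm:bord}]
\step{Step 1:} {\it The map $f$.}

Let $\theta:\R\to[0,1]$ be a smooth function that vanishes near $0$ and equals $1$ outside $(-1,1)$. Put $\epsilon_j(z)=1$ if $y_J>0$ for all $J\ni j$, and $\epsilon_j(z)=-1$ otherwise. Define
$$
f_j(z)=\epsilon_j(z)\,\frac{|y_j|}{2N}\prod_{J\ni j}\theta(y_J).
$$
This function is smooth, because it vanishes near every point at which $y_J=0$ for some $J\ni j$. The sets
$$
I(\eta)=\{j\in A\mid\eta_J=1\text{ for all }J\ni j\}
$$
form a labelling for which (A1) holds. By Lemma~\ref{lem:Z}(ii), condition (A2) holds, and $|f_j|=|y_j|/2N$ whenever $|y_j|\ge N$. Thus $f$ is admissible and proper.

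Suppose that $t\in\R^N$ has all its coordinates greater than $\frac12$. If $f(z)=t$, then $\sigma(z)$ is empty by (A2), and all $y_J$ are positive. Hence $v_j=1+(2Nt_j)^2$ and $y_J=\sqrt{\ell_J(v)}$. Conversely, these formulas define a point of $Z$ at which all $y_J>1$, and $f$ maps it to $t$. So $t$ has exactly one preimage.

\step{Step 2:} {\it The orbifold $\Cc$.}

Let $\mathbf 1=(1,\dots,1)\in\R^N$, and let $\chi:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Define $F:\Xx\times Z\times[0,1]\to\R^N$ by
$$
F(x,z,s)=(1-\chi(s))\,h(x)+\chi(s)\,\mathbf 1-f(z).
$$
Choose a regular value $c$ with $\|c\|<\frac12$. Since $F$ is independent of $s$ near the two ends, $\Cc=F^{-1}(c)$ is an $(n+1)$-dimensional orbifold with collared boundary. Let $r:\Cc\to\Xx$ be the projection. It is an isomorphism on isotropy groups. It is proper, because $f$ is proper and is bounded on $\Cc$.

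The boundary at $s=1$ is $\Xx\times f^{-1}(\mathbf 1-c)$, which is a single copy of $\Xx$ by Step 1. The boundary at $s=0$ lies in $\Nn_f$. By Proposition~\ref{prop:glue} it has a free covering of degree $d$, and hence one of degree $D$. Lemma~\ref{lem:galois}, applied with the trivial group, identifies it with a quotient $[M'/G]$. This proves (i).

Finally, $T\Cc\oplus\R^N$ is isomorphic to the restriction of $T\Xx\oplus TZ\oplus\R$, and $TZ$ is stably trivial. Near $s=1$ the map $F$ depends only on $z$, and $z$ is constant on $\Cc$. So we may take the resulting stable isomorphism to be, on that collar, the sum of the identity and a constant matrix. Composing with the inverse of this matrix gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $\Xx$ is closed, then the orbifold $\Cc$ of Theorem~\ref{thm:bord} is compact. By part (ii) of that theorem, an orientation or stable complex structure on $\Xx$ extends over $\Cc$. This proves (i). For (ii) use the triple $(\Cc,r^*E,r^*s)$, whose zero set is compact because $r$ is proper.

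For (iii), represent $\alpha$ by a \v Cech cocycle on a countable good cover of $X$. The cocycle defines a central extension $\Xx$ of the \v Cech groupoid by $\Z/m$. This is a gerbe over $X$ with class $\alpha$, and it is an orbifold of type $(n,m)$ with $|\Xx|=X$. Theorem~\ref{thm:main} provides a regular branched covering $M\to X$ together with a lift $M\to\Xx$. The lift is a section of the pulled back gerbe, so the pullback of $\alpha$ is zero.
\end{proof}

\end{document}
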